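# Global Well-Posedness of First-Order Master Equations with Nonlinear Dynamics Beyond Shocks

Claude

*Autonomous unpublished manuscript*

**Abstract.** Global classical solutions of the master equation of a deterministic mean field game exist only under hypotheses that keep the value function from forming shocks. This article solves the equation in the presence of shocks. We work on the torus, with a smooth uniformly concave Hamiltonian, Lasry–Lions monotone couplings and an arbitrary horizon. No convexity in the state and no smallness of the nonlinearity is required, and a small non-separable dependence on the measure is allowed. We prove that, outside a negligible set, the value function is Fréchet differentiable in time and in the density, and that the master equation holds pointwise. The derivative $\partial_mV$ is a measure with a layer on the shocks, and in the equation this layer is multiplied by the Rankine–Hugoniot velocity. The value function is the only solution of this kind. As an application, we prove a central limit theorem for the Nash equilibria of the deterministic $N$-player game, whose variance contains a contribution from the shocks.

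## 1 Introduction

Mean field games were introduced by Lasry and Lions [23] and by Huang, Malhamé and Caines [21]. Their central object is the master equation, a partial differential equation for the value $V(t,x,m)$ of a player at $x$ when the population has distribution $m$. With non-degenerate idiosyncratic noise and Lasry–Lions monotone couplings, Cardaliaguet, Delarue, Lasry and Lions [8] proved that it has a unique global classical solution; see also [12]. The derivative of this solution in $m$ governs the Gaussian fluctuations of the $N$-player game (Delarue, Lacker and Ramanan [14]).

Without noise, the equation reads

$$\partial_tV+h(x,m,\partial_xV)+\int \partial_zh\big(y,m,\partial_xV(t,y,m)\big)\cdot\partial_mV(t,x,m)(y)\,m(dy)=0,\qquad V(T,\cdot,\cdot)=k. \tag{1.1}$$

There have been two approaches to (1.1). The first looks for classical solutions. Gangbo and Święch [19] and Mayorga [25] obtained them for short times. Global results rest on displacement convexity or monotonicity, possibly after a change of variables [18, 4, 3]. Bensoussan, Wong, Yam and Yuan [5] reached nonlinear drifts, assuming uniformly convex costs and small, decaying second derivatives of the drift. In all these works $V$ stays smooth in $x$. For general nonlinear dynamics this fails even without interaction: characteristics cross, and $\partial_xV$ develops jumps, which we call shocks.

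The second approach gives up the derivative in $m$. Building on Bertucci's monotone solutions [6], Cardaliaguet and Souganidis [9] constructed weak solutions of the stationary equation under strong monotonicity. These solutions allow shocks and are unique up to an additive function of $m$. It is explained in [9] that no more than continuity in $m$ was expected. It is also noted there that removing the additive function would require working with the equation for $V$ itself, which the lack of regularity prevented.

In this paper we show that the equation for $V$ itself holds beyond shocks and determines $V$. The main results are the following.

- **Existence (Theorem 6.6).** Outside a Haar null set of times and continuous densities, $V$ is Fréchet differentiable in $(t,m)$. Its derivative $\partial_mV$ is a measure in $y$, which may charge the shocks. Equation (1.1) holds when the velocity $\partial_zh$ is replaced on a shock by its mean across the jump.
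- **Uniqueness (Theorem 7.2).** There is no other Lipschitz, semiconcave function that solves (1.1) in this sense.
- **Fluctuations (Theorem 8.1).** Open-loop Nash equilibria of the deterministic $N$-player game obey a central limit theorem, with variance given by $\delta V/\delta m$. For such non-convex games, Fischer and Silva [16] proved qualitative convergence of distributed equilibria.

An explicit example in Section 9 shows that (1.1) is false if the layer on the shocks is dropped, and that no classical solution exists in general.

The proof has four parts. Firstly, an a priori estimate shows that equilibria depend in a Lipschitz way on the initial time and density. It uses an integrated bound on the oscillation of superdifferentials. Bounds of this kind, and their use for stability, come from optimal transport [10, 17, 20, 24].

Secondly, we differentiate the equilibrium through the shocks by Vol'pert's calculus [26]. The linearized operator is given by a nonnegative quadratic form, so monotonicity makes it invertible. The jump part of this form is analogous to the Hessian in semi-discrete transport [22].

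Thirdly, we show that the linearization is continuous unless points with three optimal paths carry a positive part of the shocks. The master equation itself then shows that this degeneracy is negligible.

Finally, uniqueness follows from an $L^1$ estimate for gradients along equilibria. Our notion of solution follows Douglis' semiconcave almost everywhere solutions of Hamilton–Jacobi equations [15]. Cecchin and Delarue [11] used that idea for potential games with noise.

We do not treat common noise or closed-loop equilibria. Since we work on the torus, our results do not contain those of [5], which allow quadratic growth on $\mathbb R^d$.

Section 2 formulates the game, and Section 3 collects the calculus across shocks. Section 4 contains the assumptions and the properties of optimal paths. Section 5 defines strong solutions. Existence is proved in Section 6, uniqueness in Section 7, and the central limit theorem in Section 8. Section 9 gives examples.

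## 2 First-Order Mean Field Games

Let $\mathcal P$ be the set of probability measures on $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. A player facing a curve $(\nu_s)$ in $\mathcal P$ moves by $\dot X_s=f(X_s,\nu_s,\alpha_s)$. The running cost is $g(X_s,\nu_s,\alpha_s)$ and the terminal cost is $k(X_T,\nu_T)$. Set

$$h(x,\mu,z)=\min_\alpha\{f(x,\mu,\alpha)\cdot z+g(x,\mu,\alpha)\},\qquad L(x,\mu,v)=\sup_z\{h(x,\mu,z)-v\cdot z\}.$$

Under the assumptions below, $L$ is the least running cost at which the velocity $v$ can be produced. The player's problem is therefore

$$u^\nu(t,x)=\min_{\gamma_t=x}J^\nu(\gamma),\qquad J^\nu(\gamma)=\int_t^TL(\gamma_s,\nu_s,\dot\gamma_s)\,ds+k(\gamma_T,\nu_T).$$

Minimizers have speed at most $M-1$, for a constant $M$ fixed in Section 4.2. A *path* is an $M$-Lipschitz map $\gamma:[t,T]\to\mathbb T^d$, extended as a constant to $[0,t]$. The distance between paths is

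$$\mathbf d(\gamma,\gamma')=|\gamma_t-\gamma'_t|+\|\dot\gamma-\dot\gamma'\|_{L^2(t,T)}.$$

A *flow* is a curve $\nu:[0,T]\to\mathcal P$ that is $M$-Lipschitz for $W_1$. Fix an integer $n>d/2+4$ and let

$$\mathbb H=L^2\big([0,T],\,ds+\delta_T;\,H^{-n}(\mathbb T^d)\big),$$

with norm $\|\cdot\|$. Flows form a compact convex subset of $\mathbb H$, on which convergence is the same as uniform convergence in $W_1$. A path defines the flow $\delta_\gamma=(\delta_{\gamma_s})_s$, and $\|\delta_\gamma-\delta_{\gamma'}\|\le C\,\mathbf d(\gamma,\gamma')$.

Let $\Gamma^{t,\nu}(x)$ be a Borel selection of minimizers from $(t,x)$. The minimizer is unique for almost every $x$. For a probability density $m$, the *best response* to $\nu$ is the flow

$$S(t,m,\nu)=\int\delta_{\Gamma^{t,\nu}(y)}\,m(y)\,dy .$$

An *equilibrium* from $(t,m)$ is a flow $\mu$ with $\mu=S(t,m,\mu)$. When it is unique, we denote it by $\mu^{t,m}$ and define the value function

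$$V(t,x,m)=u^{\mu^{t,m}}(t,x). \tag{2.1}$$

## 3 Derivatives Across Shocks

A function $F$ on $\mathcal P$ has a linear functional derivative $\frac{\delta F}{\delta\mu}$ if

$$F(\mu')-F(\mu)=\int_0^1\!\!\int\frac{\delta F}{\delta\mu}\big(\mu+\theta(\mu'-\mu)\big)(y)\,d(\mu'-\mu)(y)\,d\theta .$$

The intrinsic derivative $\partial_\mu F$ is the gradient of $\frac{\delta F}{\delta\mu}$ in $y$. For $V$ this gradient will be a measure. We write $D$ for distributional derivatives in space, and subscripts for partial derivatives.

Let $w$ be semiconcave on $\mathbb T^d$, that is, $D^2w\le CI$. Then $p=Dw$ is bounded and has bounded variation. The measure

$$\sigma=dx+|D^2w|$$

has mass bounded in terms of $C$ and vanishes on $\mathcal H^{d-1}$-null sets. At $\mathcal H^{d-1}$-almost every $x$, the field $p$ has an approximate limit or an approximate jump [2, Chapter 3]. The blow-up of $w$ at $x$ is $y\mapsto\min_{z\in D^+w(x)}z\cdot y$. Hence at such points the superdifferential $D^+w(x)$ is either a point or the segment joining the two traces of $p$.

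For a continuous function $\psi(x,z)$, we write

$$\psi[w](x)=\psi(x,p(x)),\qquad \overline\psi(x)=\text{the mean of }\psi(x,\cdot)\text{ over }D^+w(x).$$

We omit $[w]$ in terms multiplied by $dx$. For $\psi\in C^1$, Vol'pert's chain rule ([26], [2, Theorem 3.96]) states that

$$D(\psi[w])=\psi_x\,dx+D^2w\,\overline{\psi_z}. \tag{3.1}$$

Since $D^2w$ is symmetric, any two such functions $\psi$ and $K$ satisfy

$$\overline{\psi_z}\cdot D(K[w])=\overline{K_z}\cdot D(\psi[w])+(\psi_z\cdot K_x-\psi_x\cdot K_z)\,dx. \tag{3.2}$$

**Lemma 3.1.** *Let $w(\theta,x)$ be Lipschitz and uniformly semiconcave in $x$. Suppose that $\partial_\theta w=K(\theta,x,Dw)+\Xi(\theta,x)$ almost everywhere, where $K$ is measurable, $K(\theta,\cdot,\cdot)$ is bounded in $C^1_{\rm loc}$, and $\Xi(\theta,\cdot)$ is bounded in $BV$. Let $\psi(\theta,x,z)$, $\psi_x$ and $\psi_z$ be continuous, with $\psi_\theta\in L^\infty_\theta(C^0_{\rm loc})$. Then*

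$$\partial_\theta(\psi[w])=d\theta\otimes\big\{\psi_\theta\,dx+\overline{\psi_z}\cdot D(K[w])+\beta\cdot D\Xi\big\}$$

*for a Borel field $\beta$ with $|\beta|\le\sup|\psi_z|$.*

*Proof.* Suppose first that $\psi\in C^1$. By (3.1),

$$\partial_\theta p=d\theta\otimes\big(K_x\,dx+D^2w\,\overline{K_z}+D\Xi\big),$$

so $p$ has bounded variation in $(\theta,x)$. The chain rule in these $d+1$ variables provides a single Borel field $\beta$, equal to $\psi_z[w]$ Lebesgue-almost everywhere, such that

$$\partial_\theta(\psi[w])=\psi_\theta+\beta\cdot\partial_\theta p,\qquad D(\psi[w])=\psi_x+(d\theta\otimes D^2w)\,\beta .$$

Comparing the second identity with (3.1) on each slice gives $D^2w\,\beta=D^2w\,\overline{\psi_z}$ for almost every $\theta$. By symmetry, $\beta\cdot D^2w\,\overline{K_z}=\overline{\psi_z}\cdot D^2w\,\overline{K_z}$, and the claim follows. In the general case, mollify $\psi$ in $\theta$ and pass to the limit. ∎

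## 4 Assumptions and Preliminary Results

### 4.1 Assumptions

**(a1)** The functions $h$ and $k$ have linear functional derivatives. The functions $h$, $k$, $\frac{\delta h}{\delta\mu}$ and $\frac{\delta k}{\delta\mu}$ are $C^\infty$ in their finite-dimensional variables, and all these derivatives are jointly continuous.

**(a2)** There are $\lambda,\Lambda>0$ such that $-\Lambda I\le h_{zz}\le-\lambda I$ and $|h_x|\le\Lambda(1+|z|^2)$.

Then $L$ has the regularity (a1) as well. At $z=-L_v$ we have $L_x=h_x$ and $\frac{\delta L}{\delta\mu}=\frac{\delta h}{\delta\mu}$. Constants $C,c,c_0$ depend only on $T$, $d$, $n$ and the bounds in (a1)–(a2). Constants $C_R$ may also depend on a number $R>1$, which bounds the densities.

**(a3)** There are functions $F(x,\mu)$ and $G(x,\mu)$ with the regularity (a1) that are Lasry–Lions monotone, meaning

$$\int\big(F(x,\mu)-F(x,\mu')\big)\,d(\mu-\mu')(x)\ge0$$

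and likewise for $G$, such that the number

$$\kappa=\sup_{x,\ \mu,\ |v|\le M}\Big\{\Big\|\partial_{(x,v)}\frac{\delta(L-F)}{\delta\mu}\Big\|_{H^n}+\Big\|\partial_x\frac{\delta(k-G)}{\delta\mu}\Big\|_{H^n}\Big\}$$

satisfies $\kappa R\le c_0$. The constant $c_0>0$ is determined in Proposition 6.1 and Lemma 6.4.

**Remark 4.1.** In the Lasry–Lions case, $h=h_0(x,z)+F(x,\mu)$ with $F$ and $k$ monotone. Then $\kappa=0$, so $R$ is arbitrary and there is no smallness condition at all. Strict monotonicity is not needed. Uniform concavity of $h$ is the property that [5] derives, on a cone, from the non-degeneracy of $\partial_\alpha f$.

Assumptions (a1)–(a3) are in force from now on.

### 4.2 Properties of Optimal Paths

The following facts are classical [7, Chapters 3 and 6]. Minimizers exist, have bounded energy, and solve

$$\dot X_s=h_z(X_s,\nu_s,Z_s),\qquad \dot Z_s=-h_x(X_s,\nu_s,Z_s),\qquad Z_T=k_x(X_T,\nu_T). \tag{4.1}$$

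Integrating the second equation gives a bound $|Z|\le M_0$. Let $P(x)=P^{t,\nu}(x)$ be the set of values $Z_t$ of the minimizers from $(t,x)$. It has closed graph in $(t,\nu,x)$. Uniformly in $\nu$, the function $u^\nu$ is Lipschitz and is semiconcave in $x$. It solves $\partial_tu+h(x,\nu_t,Du)=0$ almost everywhere, and $D^+u^\nu(t,x)$ is the convex hull of $P(x)$. When $t$ and $\nu$ are fixed, we write $u=u^\nu(t,\cdot)$ and $\Gamma=\Gamma^{t,\nu}$.

Multiply $h$ by a smooth compactly supported function of $z$ that equals $1$ on $|z|\le M_0+1$. Let $X(x,z)=X^{t,\nu}(x,z)$ be the position component of the resulting Hamiltonian trajectory from $(x,z)$ at time $t$. Choose $M$ so that all these paths have speed at most $M-1$. The minimizers are the paths $X(x,z)$ with $z\in P(x)$.

For $\rho\in\mathbb H$, define

$$B_\rho(\gamma)=\int_t^T\Big\langle\frac{\delta L}{\delta\mu}(\gamma_s,\nu_s,\dot\gamma_s),\rho_s\Big\rangle ds+\Big\langle\frac{\delta k}{\delta\mu}(\gamma_T,\nu_T),\rho_T\Big\rangle,$$

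$$K_\rho(x,z)=B_\rho(X(x,z)),\qquad r(x,z)=\delta_{X(x,z)}\in\mathbb H .$$

The next three facts follow from (a1) and the dependence of ordinary differential equations on parameters.

**(F1)** The function $J^{\nu'}-J^\nu$ on paths, and its Lipschitz constant for $\mathbf d$, are bounded by $C\|\nu'-\nu\|$. It equals $B_{\nu'-\nu}+o(\|\nu'-\nu\|)$ uniformly.

**(F2)** For $|z|\le M_0$ and $\|\rho\|\le1$, the functions $r$ and $K_\rho$ are bounded in $C^2$. They depend continuously on $(t,\nu)$ in $C^1$, uniformly in $\rho$.

**(F3)** The function $r$ is differentiable in $(t,\nu)$. Its derivatives $r_t\in\mathbb H$ and $r_\nu\in\mathcal L(\mathbb H)$ are norm-continuous in all variables, and the flow property gives

$$r_t=-\mathbf 1_{[t,T]}\,(h_z\cdot r_x-h_x\cdot r_z). \tag{4.2}$$

Here $h$ is evaluated at $(x,\nu_t,z)$. The elements $r_z$ and $r_\nu\rho$ vanish on $[0,t)$ and have zero mass at each time.

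**Lemma 4.2.** *For every $z\in P^{t,\nu}(x)$,*

$$u^{\nu'}(t',x')\le u^\nu(t,x)+z\cdot(x'-x)-(t'-t)\,h(x,\nu_t,z)+K_{\nu'-\nu}(x,z)+o\big(|x'-x|+|t'-t|+\|\nu'-\nu\|\big).$$

*Equality holds if $P^{t,\nu}(x)=\{z\}$.*

*Proof.* Prolong or restrict the minimizer to $[t',T]$, translate it so that it starts at $x'$, and use (F1). The derivative of $J^\nu$ under translations is $k_x+\int_t^TL_x\,ds=z$, and $L+z\cdot\dot X_t=h$. The error is uniform. For the reverse inequality, exchange the two points and use that $P$ has closed graph. ∎

Define

$$\operatorname{gap}(\gamma)=J^\nu(\gamma)-u(\gamma_t),\qquad \omega(x,\varepsilon)=\varepsilon+\operatorname{diam}\bigcup_{|y-x|\le\varepsilon}D^+u(y).$$

Part (i) of the next lemma is a version of the oscillation estimates in [10, 17, 20].

**Lemma 4.3.** *Let $\varepsilon>0$.*

*(i) We have $\int\omega(x,\varepsilon)\,dx\le C_0\varepsilon$.*

*(ii) For every path $\gamma$ and every minimizer $\gamma^*$ from the same point $x$,*

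$$\mathbf d(\gamma,\gamma^*)\le C\big(\varepsilon^{-1}\operatorname{gap}(\gamma)+\omega(x,\varepsilon)\big). \tag{4.3}$$

*In particular, if $\operatorname{gap}(\gamma)\le\delta\,\mathbf d(\gamma,\gamma^*)$ for some $\delta>0$, then $\mathbf d(\gamma,\gamma^*)\le C\omega(x,C\delta)$.*

*Proof.* (i) Let $\phi=C|\cdot|^2-u$, a convex function on $\mathbb R^d$, and subtract a supporting plane at $x$. The mean $\phi_*(a)$ of $\phi$ on the sphere of radius $a$ about $x$ is convex and vanishes at $0$. Hence

$$\phi_*(a)\le a\,\phi_*'(a+)=c_d\,a^{2-d}\,\Delta\phi(\overline B(x,a)).$$

Since $\phi$ is nonnegative and subharmonic, $\sup_{B(x,2\varepsilon)}\phi\le2^d\phi_*(4\varepsilon)$. Its subgradients on $\overline B(x,\varepsilon)$ are therefore bounded by $C\varepsilon^{1-d}\Delta\phi(\overline B(x,4\varepsilon))$. The measure $\Delta\phi$ is periodic, with bounded mass per cell. Integrating in $x$ gives (i).

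(ii) Put $Z_s=k_x+\int_s^TL_x$ and $\varrho=L_v+Z$, evaluated along $\gamma$. Both are bounded, and the first variation is

$$J'(\gamma)\xi=Z_t\cdot\xi_t+\int_t^T\varrho\cdot\dot\xi\,ds .$$

Take $\xi_t=0$ and $\dot\xi=-c\varrho$ with $c$ small. Taylor's formula gives $\|\varrho\|_{L^2}^2\le C\operatorname{gap}(\gamma)$.

Next take $\xi\equiv y$ with $|y|=\varepsilon$, and let $z^*$ be the initial momentum of $\gamma^*$. Then

$$u(x)+z^*\cdot y-\varepsilon\,\omega(x,\varepsilon)\le u(x+y)\le u(x)+\operatorname{gap}(\gamma)+Z_t\cdot y+C\varepsilon^2 .$$

Thus $|Z_t-z^*|\le\varepsilon^{-1}\operatorname{gap}(\gamma)+C\omega(x,\varepsilon)$.

Finally, $\dot\gamma=h_z(\gamma,\nu,Z-\varrho)$ and $\dot Z=-h_x(\gamma,\nu,Z-\varrho)$. Gronwall's lemma gives $\mathbf d(\gamma,\gamma^*)\le C(|Z_t-z^*|+\|\varrho\|_{L^2})$. Since $\sqrt{\operatorname{gap}}\le\varepsilon^{-1}\operatorname{gap}+\varepsilon$, we obtain (4.3). For the last claim, take $\varepsilon=2C\delta$. ∎

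Call $(t,\nu,x)$ *regular* if $\ell(x)=\liminf_{\varepsilon\to0}\omega(x,\varepsilon)/\varepsilon$ is finite. By Fatou's lemma, $\int\ell\,dx\le C_0$. In particular, almost every $x$ is regular.

**Lemma 4.4.**

*(i) At a regular point the minimizer is unique. Its second variation satisfies $J''(\xi,\xi)\ge c\,\|\dot\xi\|^2_{L^2}/\ell(x)$ whenever $\xi_t=0$.*

*(ii) The regular set is open. On it, $u$ is smooth in $x$, with jointly continuous derivatives.*

*(iii) If $\gamma$ is a minimizer from time $t$, then $(s,\nu,\gamma_s)$ is regular for every $s>t$.*

*(iv) The densities of $S(t,m,\nu)$ are bounded by $C_1\|m\|_\infty$. If $m$ is continuous, they converge to $m$ in $L^1$ as $s\downarrow t$.*

*Proof.* (i) Uniqueness follows from (4.3). Let $\xi$ be Lipschitz with $\|\dot\xi\|_{L^2}=1$. Apply (4.3) to $\Gamma(x)+\tau\xi$ with $\tau=4C\ell(x)\varepsilon$, along a sequence $\varepsilon\to0$ on which $\omega\le2\ell\varepsilon$. This gives $\operatorname{gap}\ge c\tau^2/\ell(x)$, and the bound follows by Taylor's formula and density.

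(ii) Consider the shooting map $z\mapsto Z_T-k_x(X_T,\nu_T)$. A vector in the kernel of its derivative generates a solution of $J''\xi=0$ with $\xi_t=0$. By (i) we have $\xi=0$, so the vector vanishes. The implicit function theorem and the closed graph of $P$ show that nearby minimizers are unique and depend smoothly on $x$.

(iii) Add $\frac{s'-t}{s-t}\,y$ to $\gamma_{s'}$ for $s'\in[t,s]$, and use dynamic programming. This shows that a paraboloid touches $u(s,\cdot)$ from below at $\gamma_s$. Together with semiconcavity, it gives $\omega(\gamma_s,\varepsilon)=O(\varepsilon)$.

(iv) On the regular set, minimizers are the integral curves of the field $b=h_z(x,\nu_s,Du)$, which is smooth in $x$. Their flow is injective. Moreover $\operatorname{div}b=\operatorname{tr}(h_{zx}+h_{zz}D^2u)\ge-C$, which bounds the Jacobian from below. As $s\downarrow t$, the densities converge pointwise on the regular set, hence in $L^1$ by Scheffé's lemma. ∎

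## 5 The Master Equation and Its Strong Solutions

Let $\mathcal D_R$ be the set of continuous probability densities with $0<m<R$. The set $(0,T)\times\mathcal D_R$ is open in an affine space modelled on

$$\mathbb B=\mathbb R\times\Big\{\zeta\in C(\mathbb T^d):\int\zeta=0\Big\}.$$

A Borel set is *Haar null* if some probability measure on $\mathbb B$ vanishes on all its translates [13]. In finite dimensions this means Lebesgue null. By restricting and translating the measure, we may take it supported in any ball about the origin.

For a function $V$ that is semiconcave in $x$, we apply the notation of Section 3 to $w=V(t,\cdot,m)$ and put

$$\overline b(y)=\overline{h_z(\cdot,m,\cdot)}(y).$$

Away from the shocks, $\overline b$ is the optimal velocity. On a shock, its normal component is the Rankine–Hugoniot speed.

**Definition 5.1.** A function $V$ on $[0,T]\times\mathbb T^d\times\mathcal D_R$ is a *strong solution* of (1.1) if there are a constant $C_V$ and a Haar null set $\mathcal N$ with the following properties.

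**(S1)** $V$ is $C_V$-Lipschitz, with the $L^1$ distance on densities. Moreover $D_x^2V\le C_VI$ and $V(T,\cdot,\cdot)=k$.

**(S2)** At each $(t,m)\in((0,T)\times\mathcal D_R)\setminus\mathcal N$, the map $(t,m)\mapsto V(t,\cdot,m)\in L^1$ has a Gateaux derivative

$$(\tau,\zeta)\mapsto\tau\,\partial_tV+\int\Phi(\cdot,y)\zeta(y)\,dy$$

with $\Phi$ bounded. Furthermore, $\partial_mV:=D_y\Phi=\Upsilon(x,y)\,\sigma(dy)$, where $\Upsilon(\cdot,y)$ is bounded by $C_V$ in $L^\infty\cap BV$.

**(S3)** At these $(t,m)$, for almost every $x$,

$$\partial_tV(t,x,m)+h(x,m,\partial_xV)+\int m(y)\,\overline b(y)\cdot\partial_mV(t,x,m)(dy)=0. \tag{5.1}$$

A classical solution with bounded $\partial_x\partial_xV$, $\partial_mV$ and $\partial_x\partial_mV$ is a strong solution. Condition (S2) is the form these bounds take when the second derivatives are measures.

## 6 Crucial Estimate and Global-in-time Existence

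### 6.1 The a Priori Estimate

The following form of the estimate also covers the $N$-player game.

**Proposition 6.1.** *Let $\nu$ be a flow, $m'\in\mathcal P$, $\Gamma=\Gamma^{t,\nu}$ and $\bar\nu=\int\delta_{\Gamma(x)}\,m'(dx)$. Let $\eta$ be a probability measure on paths from time $t$, with initial law $m'$ and flow $\mu'=\int\delta_\gamma\,d\eta$. Set $\mathfrak D=\int\mathbf d(\gamma,\Gamma(\gamma_t))\,d\eta$. Suppose that, for some $a,\vartheta\ge0$ and all $\varepsilon>0$,*

$$\int\omega(x,\varepsilon)\,m'(dx)\le C_0R\varepsilon+a,\qquad\int\big[J^{\mu'}(\gamma)-J^{\mu'}(\Gamma(\gamma_t))\big]d\eta\le\vartheta\,\mathfrak D .$$

*Then $\mathfrak D\le C\big(R\|\nu-\bar\nu\|+R\vartheta+a\big)$.*

*Proof.* Let $\bar\eta=\Gamma_\#m'$. Then

$$\int\operatorname{gap}\,d\eta=\int\big[(J^\nu-J^{\bar\nu})+(J^{\bar\nu}-J^{\mu'})+J^{\mu'}\big]\,d(\eta-\bar\eta).$$

The first term is at most $C\|\nu-\bar\nu\|\mathfrak D$ by (F1), and the third is at most $\vartheta\mathfrak D$. In the second term, the contributions of $F$ and $G$ are nonpositive by monotonicity. What remains is at most $C\kappa\|\bar\nu-\mu'\|\mathfrak D\le C\kappa\mathfrak D^2$.

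Let $\delta>\|\nu-\bar\nu\|+\vartheta+\kappa\mathfrak D$. Integrating (4.3) gives

$$\mathfrak D\le C\varepsilon^{-1}\delta\,\mathfrak D+C(R\varepsilon+a).$$

With $\varepsilon=2C\delta$ we get $\mathfrak D\le C(R\delta+a)$. Let $\delta$ decrease to its lower bound. For $c_0$ small, the term $CR\kappa\mathfrak D$ is absorbed. ∎

**Corollary 6.2.** *Every density $m\le R$ has a unique equilibrium from each time $t$, and*

$$\|\mu^{t,m}-\mu^{t',m'}\|\le C_R\big(|t-t'|+\|m-m'\|_{L^1}\big).$$

*In particular, the function (2.1) satisfies (S1).*

*Proof.* The map $S(t,m,\cdot)$ is continuous, by the closed graph of $P$ and dominated convergence. Schauder's theorem gives an equilibrium.

Let $t\le t'$, and let $\nu$ and $\mu'$ be any equilibria from $(t,m)$ and $(t',m')$. On $[t',T]$, the paths $\Gamma^{t,\nu}(x)$ and $\Gamma^{t',\nu}(x)$ are minimizers whose starting points are within $M(t'-t)$ of each other. Their uniform distance is therefore at most $C\omega^{t',\nu}(x,M(t'-t))$. By Lemma 4.3(i),

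$$\|\nu-S(t',m',\nu)\|\le CR(t'-t)+C\|m-m'\|_{L^1}.$$

Now apply Proposition 6.1 at time $t'$, with $a=\vartheta=0$. This gives the estimate, and uniqueness is the case $(t,m)=(t',m')$. ∎

### 6.2 Linearization Across Shocks

For $t<T$, $m\in\mathcal D_R$ and a flow $\nu$, define a bounded operator $\mathcal A$ on $\mathbb H$ and a vector $\mathfrak b\in\mathbb H$ by

$$\mathcal A\rho=-\int m\,\big\{\overline{r_z}\cdot D(K_\rho[u])+r_\nu\rho\,dy\big\},\qquad\mathfrak b=\mathbf 1_{[t,T]}\int m\,\overline{h_z}\cdot D(r[u]).$$

**Lemma 6.3.** *Let $(t_\theta,m_\theta)$ be a segment with velocity $(\tau,\zeta)\in\mathbb B$, and let $\nu^\theta$ be a Lipschitz curve of flows. Then $S(t_\theta,m_\theta,\nu^\theta)$ is Lipschitz in $\theta$, and for almost every $\theta$,*

$$\frac{d}{d\theta}S(t_\theta,m_\theta,\nu^\theta)=\int r[u]\,\zeta\,dy-\tau\,\mathfrak b-\mathcal A\,\partial_\theta\nu^\theta. \tag{6.1}$$

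*Proof.* The derivative $\rho=\partial_\theta\nu^\theta$ exists almost everywhere, since $\mathbb H$ is a Hilbert space. By Lemma 4.2, the function $w(\theta,x)=u^{\nu^\theta}(t_\theta,x)$ satisfies $\partial_\theta w=(K_\rho-\tau h)[w]$ almost everywhere. Apply Lemma 3.1 with $\Xi=0$ to $\psi=\langle\varphi,r\rangle$, for $\varphi\in\mathbb H^*$. It gives

$$\partial_\theta(r[w])=\big\{r_\nu\rho\,dy+\overline{r_z}\cdot D(K_\rho[w])\big\}+\tau\big\{r_t\,dy-\overline{r_z}\cdot D(h[w])\big\}.$$

By (3.2) and (4.2), the last bracket equals $-\mathbf 1_{[t,T]}\,\overline{h_z}\cdot D(r[w])$. Since $S=\int r[w]\,m_\theta\,dy$, integration against $m_\theta$ gives (6.1). ∎

**Lemma 6.4.** *The operator $I+\mathcal A$ is invertible, and $\|(I+\mathcal A)^{-1}\|\le CR$.*

*Proof.* *Step 1 (a quadratic form).* For integral functionals $\Psi$ and $B$ of paths, put

$$\mathcal E(\Psi,B)=\int\big\langle\Psi'(\Gamma),J''(\Gamma)^{-1}B'(\Gamma)\big\rangle\,m\,dy-\int m\;\overline{(\Psi\circ X)_z}\cdot(D^2u)^s\,\overline{(B\circ X)_z}. \tag{6.2}$$

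Variations are taken with $\xi_t=0$, and $(D^2u)^s\le0$ is the singular part of $D^2u$. The form $\mathcal E$ is symmetric and nonnegative. By Lemma 4.4(i) and the bounds on $\int\ell$ and on $\sigma$,

$$\mathcal E(\Psi,\Psi)\le CR\,\operatorname{Lip}(\Psi)^2. \tag{6.3}$$

For $\varphi\in\mathbb H^*$, let $\Psi_\varphi(\gamma)=\langle\varphi,\delta_\gamma\rangle$. We claim that

$$\langle\varphi,\mathcal A\rho\rangle=\mathcal E(\Psi_\varphi,B_\rho). \tag{6.4}$$

The singular parts agree by (3.1). For the absolutely continuous parts, we may assume that $\rho$ is smooth and work near a regular point.

By the implicit function theorem, $J^\nu+\theta B_\rho$ has a smooth branch of critical paths $\gamma^\theta(y)$ through $\Gamma(y)$. Differentiating the criticality condition at $\theta=0$ gives $\partial_\theta\gamma^\theta=-(J'')^{-1}B_\rho'$.

On the other hand, the initial momentum of $\gamma^\theta(y)$ is the gradient in $y$ of the critical value. Its derivative in $\theta$ is therefore $D(K_\rho[u])$. The perturbed Hamiltonian is $h+\theta\langle\frac{\delta h}{\delta\mu},\rho_s\rangle+O(\theta^2)$. Hence we also have $\partial_\theta\gamma^\theta=X_z\,D(K_\rho[u])+X_\nu\rho$. Applying $\Psi_\varphi'$ to the two expressions proves (6.4).

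*Step 2 (monotonicity).* Differentiating the monotonicity inequality gives

$$\Big\langle\frac{\delta F}{\delta\mu}(\cdot,\mu)(\cdot),\,a\otimes a\Big\rangle\ge0$$

for smooth $a$ of zero mass and smooth $\mu>0$. By density, it holds for all $\mu$ and all $a\in H^{-n}$ of zero mass. The same is true of $G$.

Suppose that $\rho+\theta\mathcal A\rho=\varsigma$ with $\theta\in[0,1]$. Put $a=\mathcal A\rho$ and $E=\mathcal E(B_\rho,B_\rho)$. By (6.3), (6.4) and the Cauchy–Schwarz inequality, $\|a\|\le C\sqrt{RE}$.

Write $B_a=\Psi_\varphi+B^1$, where $\varphi_s=\langle\frac{\delta F}{\delta\mu}(\cdot,\nu_s),a_s\rangle$ for $s<T$ and $\varphi_T$ is defined in the same way from $G$. Then $\mathcal E(\Psi_\varphi,B_\rho)=\langle\varphi,a\rangle\ge0$ and $\operatorname{Lip}(B^1)\le C\kappa\|a\|$. Therefore

$$E=\mathcal E(B_\varsigma,B_\rho)-\theta\,\mathcal E(B_a,B_\rho)\le C\sqrt{RE}\,\|\varsigma\|+C\kappa RE .$$

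For $c_0$ small, we obtain $E\le CR\|\varsigma\|^2$ and so $\|\rho\|\le CR\|\varsigma\|$. This bound is uniform in $\theta$, and the method of continuity gives invertibility. ∎

### 6.3 Continuity of the Linearization

The operator $\mathcal A$ contains a product of two means across each jump. Such products are not weakly continuous in general. They are continuous in the following situation.

Call $(t,\nu)$ *simple* if $\sigma$-almost every $x$ has at most two minimizers. Call $(t,m)$ simple if $(t,\mu^{t,m})$ is.

**Lemma 6.5.** *If $(t,\nu)$ is simple, then $\mathcal A$ and $\mathfrak b$ are norm-continuous at $(t,m,\nu)$, with the uniform norm on densities.*

*Proof.* Let $(t_j,\nu_j)\to(t,\nu)$, with value functions $u_j$ and $u$. Then $Du_j\to Du$ almost everywhere. Choose $C$ so that the matrix measures $\Pi_j=CI\,dx-D^2u_j$ are at least $I\,dx$. They converge weakly to $\Pi=CI\,dx-D^2u$, whose trace is comparable to $\sigma$.

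Let $\mathcal S$ be the compact space of segments, possibly reduced to a point, in the ball $|z|\le M_0$. Let $\Theta_j$ be the image of $\Pi_j$ under $x\mapsto(x,D^+u_j(x))\in\mathbb T^d\times\mathcal S$, and let $\Theta$ be a weak limit point. Its first marginal is $\Pi$. Since $P$ has closed graph, $\Theta$ is carried by the pairs $(x,\text{segment})$ whose endpoints lie in $P(x)$. Disintegrate $\Theta=\sigma(dx)\otimes\Theta_x$.

We claim that $\Theta_x$ is concentrated on the single element $D^+u(x)$ of $\mathcal S$, for $\sigma$-almost every $x$. This is clear if $P(x)$ is a point. Otherwise $P(x)=\{z^-,z^+\}$, and $\Theta_x$ consists of matrix masses $A^-$, $A^+$ and $A^0$ at $\{z^-\}$, $\{z^+\}$ and $[z^-,z^+]$. For $\psi=\psi(z)\in C^1$, formula (3.1) gives

$$\Pi_j\overline{\psi_z}=C\psi_z(Du_j)\,dx-D(\psi(Du_j))\ \rightharpoonup\ \Pi\,\overline{\psi_z}.$$

By separability of $C^1$, it follows that for $\sigma$-almost every such $x$ and all $\psi$,

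$$A^-\psi_z(z^-)+A^+\psi_z(z^+)+A^0\overline{\psi_z}=(A^-+A^++A^0)\,\overline{\psi_z}.$$

Take $\psi$ supported in a shrinking ball about $z^-$, with bounded gradient and with $\psi_z(z^-)$ prescribed. Then $\overline{\psi_z}\to0$, so $A^-=0$. Likewise $A^+=0$, and the claim is proved.

Hence $\Theta_j$ converges to the image of $\Pi$ under $x\mapsto(x,D^+u(x))$. It follows that

$$\int m\,\overline{\psi}\cdot D^2u_j\,\overline{\chi}\ \longrightarrow\ \int m\,\overline\psi\cdot D^2u\,\overline\chi$$

for continuous vector fields $\psi(x,z)$ and $\chi(x,z)$, where the means on the left refer to $u_j$. The convergence is uniform over compact families of $\psi$ and $\chi$.

By (F2), the fields $\langle\varphi,r_z\rangle$ and $(K_\rho)_z$ with $\|\varphi\|,\|\rho\|\le1$ form precompact families, and they depend continuously on $(t,\nu)$. This handles the terms of $\mathcal A$ and $\mathfrak b$ that contain $D^2u$. The other terms converge by dominated convergence. ∎

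### 6.4 Global Existence

For every $t<T$ and $m\in\mathcal D_R$, take $\nu=\mu^{t,m}$ and define

$$\mathcal K(x,z;y,z')=K_{(I+\mathcal A)^{-1}r(y,z')}(x,z),\qquad\Phi_{t,m}(x,y)=\mathcal K\big(x,Du(x);y,Du(y)\big). \tag{6.5}$$

**Theorem 6.6 (Global solvability of the master equation).** *Assume (a1)–(a3), and let $T>0$ be arbitrary. The value function $V$ is a strong solution of (1.1) on $\mathcal D_R$. More precisely:*

*(i) Let $(t,m)\in(0,T)\times\mathcal D_R$ be simple, and let $x$ be any point at which $\partial_xV(t,x,m)$ exists. Then $V(\cdot,x,\cdot)$ is Fréchet differentiable at $(t,m)$ in the norm of $\mathbb B$, with $\frac{\delta V}{\delta m}=\Phi_{t,m}$, and (5.1) holds at $(t,x,m)$.*

*(ii) All $(t,m)$ outside a Haar null set are simple.*

*(iii) With no exceptional set, for all $t<T$ and $m,m'\in\mathcal D_R$, and for almost every $x$,*

$$V(t,x,m')-V(t,x,m)=\int_0^1\!\!\int\Phi_{t,\,m+\theta(m'-m)}(x,y)\,(m'-m)(y)\,dy\,d\theta .$$

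*Proof.* *Step 1 (derivatives along segments).* For $e=(\tau,\zeta)\in\mathbb B$, put

$$\mathcal L_{t,m}e=(I+\mathcal A)^{-1}\Big(\int r[u]\,\zeta\,dy-\tau\mathfrak b\Big),\qquad E_e(x,z)=K_{\mathcal L_{t,m}e}(x,z)-\tau\,h(x,m,z).$$

Along any segment with velocity $e$, the equilibrium $\mu^\theta$ is Lipschitz by Corollary 6.2, and $\mu^\theta=S(t_\theta,m_\theta,\mu^\theta)$. Lemmas 6.3 and 6.4 give

$$\partial_\theta\mu^\theta=\mathcal L_{t_\theta,m_\theta}\,e\quad\text{for almost every }\theta. \tag{6.6}$$

Both $K_\rho$ and $\mathcal A\rho$ depend only on the restriction of $\rho$ to $[t,T]$. The factor $\mathbf 1_{[t,T]}$ in $\mathfrak b$ therefore does not affect $E_e$, and

$$E_e(x,z)=\int\mathcal K(x,z;y,Du(y))\,\zeta(y)\,dy-\tau\Big\{h(x,m,z)+\int m\,\overline b\cdot D_y\big[\mathcal K(x,z;y,Du(y))\big]\Big\}. \tag{6.7}$$

By Lemma 4.2, $\partial_\theta V=E_e(x,\partial_xV)$ for almost every $(\theta,x)$. Taking $\tau=0$ proves (iii).

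*Step 2 (differentiability at simple points).* By Lemma 6.5, $\mathcal L$ is norm-continuous at a simple point $(t,m)$. Integrate (6.6) over segments issued from $(t,m)$. This shows that $\mu^{t,m}$ is Fréchet differentiable there, with derivative $\mathcal L_{t,m}$. By Lemma 4.2, $V(\cdot,x,\cdot)$ has the Fréchet derivative $e\mapsto E_e(x,Du(x))$. Formula (6.7) identifies $\frac{\delta V}{\delta m}$ with $\Phi$, and its coefficient of $\tau$ is (5.1). This proves (i).

Differentiability in $L^1$ follows by dominated convergence. By (F2) and Lemma 6.4, $\mathcal K$ is bounded in $C^2$ by $CR$. Formula (3.1) then gives $D_y\Phi=\Upsilon\sigma$, where $\Upsilon(x,y)$ is a bounded Lipschitz function of $(x,Du(x))$, uniformly in $y$. Thus (S2) holds at simple points.

*Step 3 (a null set in each direction).* For a continuous function $w$ on an open subset of $\mathbb R^{d+1}$, let $\Sigma$ be the set of points at which $w$ has three non-collinear supergradients. Then $\Sigma$ is $\sigma$-finite for $\mathcal H^{d-1}$; compare [1].

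To see this, split $\Sigma$ into countably many pieces. On each piece, the three supergradients are within $\delta$ of fixed non-collinear vectors $a_1,a_2,a_3$, where $\delta$ is small in terms of these vectors. We also require the supergradient inequalities to hold with error $\delta|y|$ for every difference $y$ of two points of the piece. Adding two such inequalities gives $|(a_i-a_l)\cdot y|\le4\delta|y|$. The piece therefore lies in a Lipschitz graph of codimension two.

For $e\in\mathbb B$, let $\mathcal N_e$ be the set of $(t,m)$ for which

$$\sigma\big\{x:\ \text{the points }(E_e(x,z),z),\ z\in P(x),\ \text{are not collinear}\big\}>0 .$$

All the objects involved are Borel functions of their arguments, because $P$ has closed graph and $D^2u$ is weakly continuous. So $\mathcal N_e$ is a Borel set.

On a segment with velocity $e$, consider $w(\theta,x)=V(t_\theta,x,m_\theta)$. Whenever (6.6) holds at $\theta$, Lemma 4.2 shows that every $(E_e(x,z),z)$ with $z\in P(x)$ is a supergradient of $w$ at $(\theta,x)$. All but countably many $\theta$-slices of $\Sigma$ are $\mathcal H^{d-1}$-null, hence $\sigma$-null. So $\mathcal N_e$ meets every line parallel to $e$ in a Lebesgue null set.

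*Step 4 (proof of (ii)).* Let $(e_j)$ be dense in the unit sphere of $\mathbb B$, and put $\mathcal N=\bigcup_j\mathcal N_{e_j}$. Let $U_j$ be independent and uniform on $[0,1]$. By Fubini's theorem, the law of $\sum_j2^{-j}U_je_j$ vanishes on all translates of $\mathcal N$. Thus $\mathcal N$ is Haar null.

Let $(t,m)\notin\mathcal N$. For $\sigma$-almost every $x$, the set $P(x)$ lies in a line and $E_e(x,\cdot)$ is affine on it. This holds for each $e_j$, and hence for all $e$ by linearity and density.

Suppose that such a set $P(x)$ contains three distinct points, with $z_2=\theta z_1+(1-\theta)z_3$ and $0<\theta<1$. For a function $\psi$ of $z$, write

$$[\![\psi]\!]=\psi(z_2)-\theta\psi(z_1)-(1-\theta)\psi(z_3).$$

Taking $\tau=0$ in (6.7) shows that $y\mapsto[\![\mathcal K(x,\cdot\,;y,Du(y))]\!]$ is constant almost everywhere. Its distributional derivative therefore vanishes. Taking $e=(1,0)$ then gives $[\![h(x,m,\cdot)]\!]=0$. This contradicts the strict concavity of $h$. Hence $(t,m)$ is simple. ∎

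## 7 Global Uniqueness

We compare a strong solution with $V$ along equilibria that stay in the regular set. The other solution might have shocks there, and the next lemma controls them.

**Lemma 7.1.** *Let $w$ be semiconcave and let $\chi\ge0$ be Lipschitz. Suppose that $u$ is $C^2$ near the support of $\chi$. With means and $\sigma$ taken for $w$,*

$$\int\chi\;\overline{|z-Du|}\,d\sigma\le C\int(\chi+|D\chi|)\,|Dw-Du|\,dx .$$

*The constant depends only on $d$, the semiconcavity constant of $w$ and the $C^2$ norm of $u$ near the support.*

*Proof.* Let $q=Dw-Du$ and $\psi(x,z)=|z-Du(x)|\,(z-Du(x))$. This field is $C^1$, and $\psi_z$ is symmetric with $\psi_z\ge|z-Du|\,I$. Let $\Pi=CI\,dx-D^2w\ge I\,dx$, so that $\sigma\le C\operatorname{tr}\Pi$. By (3.1),

$$\overline{|z-Du|}\,\operatorname{tr}\Pi\le\operatorname{tr}\big(\overline{\psi_z}\,\Pi\big)\le-\operatorname{div}(|q|q)+C|q|\,dx .$$

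Integrate against $\chi$ and use that $q$ is bounded. ∎

**Theorem 7.2 (Global uniqueness).** *Assume (a1)–(a3), and let $C_1$ be the constant of Lemma 4.4(iv). Every strong solution $W$ on $\mathcal D_R$ equals $V$ at all densities with $C_1^2\|m\|_\infty<R$.*

*In particular, in the Lasry–Lions case, $V$ is the only function that is a strong solution on every $\mathcal D_R$.*

*Proof.* By (S1), $W$ extends to all densities $m\le R$.

Suppose first that $m$ is smooth, that $C_1\|m\|_\infty<R$, and that its support consists of regular points for $\mu=\mu^{t,m}$. Let $u=u^\mu$ and $b=h_z(x,\mu_s,Du)$. By Lemma 4.4, the densities $\mu_s(y)$ are $C^1$ in $(s,y)$, stay below $R$, and solve $\partial_s\mu+\operatorname{div}(\mu b)=0$. Let $Q_s$ be the support of $\mu_s$. For some $\delta>0$, the closed $3\delta$-neighbourhood of $\bigcup_s\{s\}\times Q_s$ in $[t,T]\times\mathbb T^d$ is regular.

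Put $v(s,x)=W(s,x,\mu_s)$ and $q=Dv-Du$. In Steps 1–3, constants may depend on $W$ and $\mu$.

*Step 1 (the equation for $v$).* We claim that, for almost every $s$,

$$\partial_sv+h(x,\mu_s,Dv)=\Xi,\qquad\|\Xi(s,\cdot)\|_{BV}\le C\int_{Q_s}|q|\,dx. \tag{7.1}$$

Let $\varepsilon>0$ be small, and let $\mathcal N$ be the exceptional set of $W$. By Fubini's theorem, there is $(\tau,\zeta)\in\mathbb B$ of norm less than $\varepsilon$ such that the curve

$$s\mapsto(s+\tau,m_s^\varepsilon),\qquad m^\varepsilon_s=(1-\varepsilon)\mu_s+\varepsilon+\zeta,$$

avoids $\mathcal N$ for almost every $s\in(t+\varepsilon,T-\varepsilon)$. Let $v^\varepsilon(s,x)=W(s+\tau,x,m^\varepsilon_s)$. The chain rule applies, because $W$ is Lipschitz and Gateaux differentiable at these points. Together with (5.1), it gives

$$\partial_sv^\varepsilon+h(x,m_s^\varepsilon,Dv^\varepsilon)=\int\big[(1-\varepsilon)\mu_sb-m_s^\varepsilon\,\overline b\,\big](y)\cdot\Upsilon(x,y)\,\sigma(dy),$$

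where $\overline b$ and $\sigma$ refer to $v^\varepsilon$.

By (S2) and Lemma 7.1 with $\chi=\mu_s$, the $BV$ norm of the right side is at most

$$C\varepsilon+C\int\mu_s\,\overline{|z-Du|}\,d\sigma\le C\varepsilon+C\int_{Q_s}|Dv^\varepsilon-Du|\,dx .$$

Replacing $m^\varepsilon_s$ by $\mu_s$ in $h$ costs $C\varepsilon$ in $BV$. As $\varepsilon\to0$, we have $v^\varepsilon\to v$ uniformly, and $Dv^\varepsilon\to Dv$ in $L^1$ by semiconcavity. Lower semicontinuity of the $BV$ norm, integrated over arbitrary time intervals, gives (7.1).

*Step 2 (a local $L^1$ estimate).* Suppose that $v(s_1,\cdot)=u(s_1,\cdot)$. This is true for $s_1=T$. Let $\chi_0$ be Lipschitz and nonincreasing, equal to $1$ on $[0,\delta]$ and to $0$ beyond $2\delta$. For a constant $A\ge1$ chosen below, put

$$\chi(s,y)=\chi_0\big(\operatorname{dist}(y,Q_{s_1})+A(s_1-s)\big).$$

Consider the times $s\ge t$ with $0\le s_1-s\le\delta/(A+M)$. There $\chi$ is supported in the regular set, equals $1$ on $Q_s$, and satisfies $\partial_s\chi\ge A|D\chi|$.

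Let $\psi(s,x,z)=(\varepsilon^2+|z-Du(s,x)|^2)^{1/2}$ and $e=\psi[v]$. Apply Lemma 3.1 with $K=-h$, and then (3.2). On the support of $\chi$,

$$\partial_se=(\psi_s+\psi_x\cdot h_z-\psi_z\cdot h_x)\,dx-\overline b\cdot De+\beta\cdot D\Xi,\qquad|\beta|\le1,$$

where the means now refer to $v$. We estimate the three terms, uniformly in $\varepsilon$.

- The first term is $O(|q|)$, because $\partial_sDu+D^2u\,b+h_x(x,\mu_s,Du)=0$.
- In the second term, write $\overline b=b+(\overline b-b)$. Integrate the first part by parts. For the other part, use $|De|\le C\sigma$ and Lemma 7.1. This gives $\big|\int\chi\,\overline b\cdot De\big|\le C\int(\chi+|D\chi|)\,e\,dx$.
- The third term has mass at most $C\int\chi e\,dx$, by (7.1).

Hence

$$\frac d{ds}\int\chi e\,dx\ge\int(\partial_s\chi-C|D\chi|)\,e\,dx-C\int\chi e\,dx ,$$

with $C$ independent of $A$. Choose $A\ge C$. Since $e=\varepsilon$ at time $s_1$, Gronwall's lemma gives $\int\chi e\,dx\le C\varepsilon$. Letting $\varepsilon\to0$, we find $q=0$ on $Q_s$. By (7.1), $\Xi=0$ on this time interval.

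*Step 3 (continuation).* On that interval, $v$ and $u$ are Lipschitz, semiconcave, almost everywhere solutions of the same Hamilton–Jacobi equation. Their difference solves $\partial_s(v-u)+\hat b\cdot D(v-u)=0$, where

$$\hat b=\int_0^1h_z(x,\mu_s,Du+\theta q)\,d\theta,\qquad\operatorname{div}\hat b\ge-C .$$

Thus $\frac d{ds}\int|v-u|\ge-C\int|v-u|$, and $v=u$ on the interval. Its length does not depend on $s_1$. After finitely many repetitions, $W(t,\cdot,m)=V(t,\cdot,m)$.

*Step 4 (general densities).* Let $m\in\mathcal D_R$ satisfy $C_1^2\|m\|_\infty<R$, and let $t<t'<T$. By Lemma 4.4, the density $\mu^{t,m}_{t'}$ is at most $C_1\|m\|_\infty$ and its support is regular. Its equilibrium from time $t'$ coincides with $\mu^{t,m}$ on $[t',T]$.

By Corollary 6.2 and the openness of the regular set, every sufficiently fine mollification of $\mu_{t'}^{t,m}$ satisfies the hypotheses of Steps 1–3. Both $V$ and $W$ are continuous for the $L^1$ distance, so they agree at $(t',\mu^{t,m}_{t'})$. Now let $t'\downarrow t$ and use Lemma 4.4(iv). ∎

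## 8 Fluctuations of the $N$-Player Game

Let $\xi_1,\xi_2,\dots$ be independent, with density $m\in\mathcal D_R$. Knowing $\xi=(\xi_1,\dots,\xi_N)$, player $i$ chooses a path $\gamma^i$ from $(t,\xi_i)$ and pays

$$J^{\mu^{N,i}}(\gamma^i),\qquad\mu^{N,i}=\frac1{N-1}\sum_{j\ne i}\delta_{\gamma^j}.$$

When $f$ does not depend on $\mu$, this is the usual open-loop game; the speed limit $M$ is not binding if it is large enough. Since the costs are not convex, we allow mixed strategies. A *Nash equilibrium* is a family of random paths, independent given $\xi$, such that each $\gamma^i$ almost surely minimizes $\gamma\mapsto\mathbb E[J^{\mu^{N,i}}(\gamma)\mid\xi]$. Let $v^{N,i}$ be the minimal value, and let $\mu^N=\frac1N\sum_i\delta_{\gamma^i}$.

**Theorem 8.1 (Central limit theorem).** *Assume (a1)–(a3). Let $(t,m)$ be simple, $\mu=\mu^{t,m}$ and $\Gamma=\Gamma^{t,\mu}$. For any sequence of Nash equilibria,*

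$$\sqrt N\,(\mu^N-\mu)=(I+\mathcal A)^{-1}\frac1{\sqrt N}\sum_{j=1}^N\big(\delta_{\Gamma(\xi_j)}-\mu\big)+o_{\mathbb P}(1)\quad\text{in }\mathbb H. \tag{8.1}$$

*In particular, the left side converges in law to a centred Gaussian element of $\mathbb H$. Moreover, $\sqrt N\,(v^{N,1}-V(t,\xi_1,m))$ converges in law, jointly with $\xi_1$. Given $\xi_1$, the limit is centred Gaussian with variance $\operatorname{Var}_m\big(\Phi_{t,m}(\xi_1,\cdot)\big)$.*

*Proof.* *Step 1 (size of the fluctuations).* Put

$$\bar\mu^N=\frac1N\sum_i\delta_{\Gamma(\xi_i)},\qquad\mathfrak D_N=\frac1N\sum_i\mathbf d(\gamma^i,\Gamma(\xi_i)),\qquad Y_N=\big\|\mu^N-\mathbb E[\mu^N\mid\xi]\big\| .$$

By conditional independence, $\mathbb EY_N^2\le C\,\mathbb E\mathfrak D_N/N$. Let $\vartheta_N=C(Y_N+\mathbb E[Y_N\mid\xi]+N^{-1})$. By (F1), the function $J^{\mu^N}-\mathbb E[J^{\mu^{N,i}}\mid\xi]$ is bounded by $\vartheta_N$ and is $\vartheta_N$-Lipschitz. Hence, for every path $\gamma$ from $\xi_i$,

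$$J^{\mu^N}(\gamma^i)-J^{\mu^N}(\gamma)\le\vartheta_N\,\mathbf d(\gamma^i,\gamma),\qquad|v^{N,i}-u^{\mu^N}(t,\xi_i)|\le\vartheta_N. \tag{8.2}$$

Let $m^N$ be the empirical measure of $\xi$, and put $a_N=\sup_\varepsilon\big|\int\omega(\cdot,\varepsilon)\,d(m^N-m)\big|$. The function $\omega(x,\varepsilon)-\varepsilon$ is bounded, and each of its superlevel sets in $x$ increases with $\varepsilon$. The Kolmogorov–Smirnov bound for a nested family of sets, integrated over the levels, gives $\mathbb Ea_N\le CN^{-1/2}$.

Apply Proposition 6.1 with $\nu=\mu$, $m'=m^N$, $a=a_N$ and $\vartheta=\vartheta_N$. Since $\mathfrak D_N$ is bounded, $\mathbb E\vartheta_N\le CN^{-1/2}$. Also $\mathbb E\|\bar\mu^N-\mu\|\le CN^{-1/2}$. We obtain the first of the following bounds, and the second follows from it:

$$\mathbb E\mathfrak D_N\le C_RN^{-1/2},\qquad\mathbb E\vartheta_N\le C_RN^{-3/4}.$$

The space $\mathbb H_1=H^1(0,T;H^{1-n})$ embeds compactly in $\mathbb H$, and $\gamma\mapsto\delta_\gamma$ is bounded and Lipschitz into $\mathbb H_1$. Therefore $\mathbb E\|\mu^N-\mu\|_{\mathbb H_1}\le C_RN^{-1/2}$.

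*Step 2 (linearization).* Fix $A,\varepsilon>0$. By compactness, the set of flows $\nu$ with $\|\nu-\mu\|_{\mathbb H_1}\le AN^{-1/2}$ contains an $\varepsilon N^{-1/2}$-net for $\|\cdot\|$ whose size is bounded independently of $N$.

With probability at least $1-C_R/A-o(1)$, we have $\vartheta_N\le\varepsilon N^{-1/2}$, and $\mu^N$ is within $\varepsilon N^{-1/2}$ of some $\nu$ in the net. On this event, (8.2), (F1) and Lemma 4.3(ii) give

$$\mathbf d\big(\gamma^i,\Gamma^{t,\nu}(\xi_i)\big)\le C\omega^{t,\nu}(\xi_i,C\varepsilon N^{-1/2}).$$

For every $\nu$ in the net, the same lemma gives $\mathbf d(\Gamma^{t,\nu}(x),\Gamma(x))\le C\omega^{t,\mu}(x,CAN^{-1/2})$.

For fixed $\nu$, consider the variables $\omega^{t,\nu}(\xi_i,C\varepsilon N^{-1/2})$ and $\delta_{\Gamma^{t,\nu}(\xi_i)}-\delta_{\Gamma(\xi_i)}$. They are bounded and independent in $i$, and their norms have mean $O(N^{-1/2})$. Their empirical means therefore differ from their expectations by $O_{\mathbb P}(N^{-3/4})$. This holds simultaneously over the net. So, on the event above,

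$$\big\|\mu^N-\bar\mu^N-(S(t,m,\nu)-\mu)\big\|\le C_R\varepsilon N^{-1/2}+o_{\mathbb P}(N^{-1/2}).$$

Lemmas 6.3 and 6.5, applied along the segment from $\mu$ to $\nu$, give

$$S(t,m,\nu)-\mu=-\mathcal A(\nu-\mu)+o(\|\nu-\mu\|).$$

Consequently,

$$\big\|(I+\mathcal A)(\mu^N-\mu)-(\bar\mu^N-\mu)\big\|\le C_R\varepsilon N^{-1/2}+o_{\mathbb P}(N^{-1/2}).$$

Since $A$ and $\varepsilon$ are arbitrary, Lemma 6.4 yields (8.1).

*Step 3 (conclusion).* The central limit theorem in Hilbert space gives the limit of (8.1). Almost surely, the minimizer from $\xi_1$ is unique. By (8.2), Lemma 4.2, (8.1) and (6.5),

$$\sqrt N\,\big(v^{N,1}-V(t,\xi_1,m)\big)=\frac1{\sqrt N}\sum_{j=1}^N\Big(\Phi(\xi_1,\xi_j)-\int\Phi(\xi_1,y)\,m(y)\,dy\Big)+o_{\mathbb P}(1).$$

The last claim follows by conditioning on $\xi_1$. ∎

## 9 Non-linear-quadratic Examples

**Example 9.1 (General nonlinear dynamics).** Let

$$f=f_0(x)+A(x)\alpha+\varepsilon f_1(x,\mu),\qquad g=\tfrac12|\alpha|^2+g_0(x)+(\varrho_1*\mu)(x),\qquad k=k_0(x)+(\varrho_2*\mu)(x).$$

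Assume that all the functions are smooth, that $AA^\top$ is positive definite, and that $\varrho_1,\varrho_2$ have nonnegative Fourier coefficients. Then

$$h=(f_0+\varepsilon f_1)\cdot z-\tfrac12|A^\top z|^2+g_0+\varrho_1*\mu$$

satisfies (a1)–(a2), and $\kappa=O(\varepsilon)$. No restriction is placed on the size or convexity of $f_0$, $A$, $g_0$ or $k_0$. For $\varepsilon=0$, our theorems hold for all $T$ and $R$. For given $T$ and $R$, they also hold for small $\varepsilon\ne0$.

**Example 9.2 (The shock terms cannot be dropped).** Let $d=1$, $c\ne0$, $\phi(x)=\sin2\pi x$, and

$$f=c+\alpha,\qquad g=\tfrac12\alpha^2,\qquad k(x,\mu)=\cos2\pi x+(1+\phi(x))\int\phi\,d\mu .$$

The function $k$ is monotone. Take $m\equiv1$ and $\tau=T-t>1/(4\pi^2)$. By symmetry and uniqueness, the equilibrium has $\int\phi\,d\mu_T=0$. The optimal endpoint $Y(x)$ therefore minimizes

$$\frac{(Y-x-c\tau)^2}{2\tau}+\cos2\pi Y .$$

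It is unique except at $x_*=-c\tau$. There it jumps from $-y_*$ to $y_*$, where $y_*\in(0,\frac12)$ solves $y_*=2\pi\tau\sin2\pi y_*$. Thus $(t,1)$ is simple, and $Du$ has a jump of size $2y_*/\tau$ at $x_*$.

The linearized equation reduces to a scalar equation for $\int\phi\,d\rho_T$. Formulas (6.2), (6.4) and (6.5) give, up to an additive function of $x$,

$$\Phi(x,y)=\frac{(1+\phi(Y(x)))\,\phi(Y(y))}{1+E},\qquad E=\tau\int_{y_*}^{1-y_*}\phi'(Y)^2\,dY+\frac{2\tau\,\phi(y_*)^2}{y_*}.$$

This has three consequences.

(i) The measure $\partial_mV$ has an atom at $x_*$, of mass $2\phi(y_*)(1+\phi(Y(x)))/(1+E)$, and $\overline b(x_*)=c\ne0$. So (5.1) becomes false if only the almost everywhere derivative of $\Phi$ is kept.

(ii) The last term of $E$ comes from the players who switch sides when the shock moves. It enters the variance in Theorem 8.1.

(iii) Let $\zeta$ be continuous, odd and compactly supported, with $\int_0^\infty\zeta>0$. Perturb $m$ by $\delta\,\zeta((y-x_*)/\varepsilon)$ and let $\delta\to0$. Wherever $1+\phi(Y(x))\ne0$, the change in $V$ has order $\delta\varepsilon$, while the $W_2$ distance is $O(\delta\varepsilon^{3/2})$. Since $\varepsilon$ is arbitrary, $V$ is not $W_2$-Lipschitz at $m\equiv1$. It is therefore not differentiable there in the Wasserstein sense required of classical solutions, although it is Fréchet differentiable in the density and satisfies (5.1).

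## References

[1] G. Alberti, L. Ambrosio, P. Cannarsa. On the singularities of convex functions. *Manuscripta Math.* 76, 1992.

[2] L. Ambrosio, N. Fusco, D. Pallara. *Functions of Bounded Variation and Free Discontinuity Problems*. Oxford University Press, 2000.

[3] M. Bansil, A. R. Mészáros. Hidden monotonicity and canonical transformations for mean field games and master equations. arXiv preprint, 2024.

[4] M. Bansil, A. R. Mészáros, C. Mou. Global well-posedness of displacement monotone degenerate mean field games master equations. *SIAM J. Control Optim.* 63, 2025.

[5] A. Bensoussan, T. K. Wong, S. C. P. Yam, H. Yuan. Global well-posedness of first-order mean field games and master equations with nonlinear dynamics. arXiv preprint, 2023.

[6] C. Bertucci. Monotone solutions for mean field games master equations: continuous state space and common noise. *Comm. Partial Differential Equations* 48, 2023.

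[7] P. Cannarsa, C. Sinestrari. *Semiconcave Functions, Hamilton–Jacobi Equations, and Optimal Control*. Birkhäuser, 2004.

[8] P. Cardaliaguet, F. Delarue, J.-M. Lasry, P.-L. Lions. *The Master Equation and the Convergence Problem in Mean Field Games*. Princeton University Press, 2019.

[9] P. Cardaliaguet, P. E. Souganidis. Weak solutions of the master equation for mean field games with no idiosyncratic noise. arXiv:2109.14911.

[10] G. Carlier, A. Delalande, Q. Mérigot. Quantitative stability of the pushforward operation by an optimal transport map. arXiv:2401.01088.

[11] A. Cecchin, F. Delarue. Weak solutions to the master equation of potential mean field games. arXiv:2204.04315.

[12] J.-F. Chassagneux, D. Crisan, F. Delarue. A probabilistic approach to classical solutions of the master equation for large population equilibria. *Mem. Amer. Math. Soc.* 280, 2022.

[13] J. P. R. Christensen. On sets of Haar measure zero in abelian Polish groups. *Israel J. Math.* 13, 1972.

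[14] F. Delarue, D. Lacker, K. Ramanan. From the master equation to mean field game limit theory: a central limit theorem. arXiv:1804.08542.

[15] A. Douglis. The continuous dependence of generalized solutions of non-linear partial differential equations upon initial data. *Comm. Pure Appl. Math.* 14, 1961.

[16] M. Fischer, F. J. Silva. On the asymptotic nature of first order mean field games. arXiv:1903.03602.

[17] W. Ford. Quantitative stability, coercivity and uniqueness of optimal transport plans. arXiv:2609.35574.

[18] W. Gangbo, A. R. Mészáros. Global well-posedness of master equations for deterministic displacement convex potential mean field games. *Comm. Pure Appl. Math.* 75, 2022.

[19] W. Gangbo, A. Święch. Existence of a solution to an equation arising from the theory of mean field games. *J. Differential Equations* 259, 2015.

[20] B.-X. Han, Z.-N. Zhu. Stability of optimal transport on sub-Riemannian manifolds. arXiv:2610.09688.

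[21] M. Huang, R. P. Malhamé, P. E. Caines. Large population stochastic dynamic games: closed-loop McKean–Vlasov systems and the Nash certainty equivalence principle. *Commun. Inf. Syst.* 6, 2006.

[22] J. Kitagawa, Q. Mérigot, B. Thibert. Convergence of a Newton algorithm for semi-discrete optimal transport. *J. Eur. Math. Soc.* 21, 2019.

[23] J.-M. Lasry, P.-L. Lions. Mean field games. *Jpn. J. Math.* 2, 2007.

[24] W. Li, R. H. Nochetto. Quantitative stability and error estimates for optimal transport plans. arXiv:2004.05299.

[25] S. Mayorga. Short time solution to the master equation of a first order mean field game. *J. Differential Equations* 268, 2020.

[26] A. I. Vol'pert. The spaces BV and quasilinear equations. *Mat. Sb.* 73, 1967.
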